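# The extremal function for clique immersions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $t$ and all $n\ge t-2$, the maximum number of edges in an $n$-vertex graph with no $K_t$-immersion is exactly $(t-2)n-\binom{t-1}{2}$. Hence minimum degree $2t-4$ forces a $K_t$-immersion, and so does chromatic number $2t-3$. The best previous bounds were $7t+7$ and $3.54t+4$. We also show that average degree $(2+o(1))t$ forces a strong $K_t$-immersion, which is asymptotically optimal.

## 1. Introduction

Graphs are finite and simple unless called multigraphs. An *immersion* of $H$ in $G$ maps the vertices of $H$ to distinct *branch vertices* of $G$, and the edges of $H$ to pairwise edge-disjoint paths joining the corresponding branch vertices. It is *strong* if no branch vertex is interior to one of these paths. Both containment relations are transitive.

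How many edges force a $K_t$-immersion? For minors, Mader [19] showed that the extremal function is $(t-2)n-\binom{t-1}2$ when $t\le7$. This formula fails for large $t$, where Thomason [21] found the asymptotic answer.

For immersions, the answer was known only up to a constant factor. DeVos, Dvořák, Fox, McDonald, Mohar and Scheide [8] proved that minimum degree $200t$ forces a strong $K_t$-immersion. Dvořák and Yepremyan [9] reduced this to $11t+7$. Gauthier, Le and Wollan [11] showed that minimum degree $7t+7$ forces a $K_t$-immersion. This gives $(7t+6)n$, the best previous bound on the extremal function that we know of. We determine the function exactly for large $t$.

**Theorem 1.** There is $t_0$ such that, for all $t\ge t_0$ and $n\ge t-2$, the maximum number of edges in an $n$-vertex graph with no $K_t$-immersion is
$$(t-2)n-\binom{t-1}{2}.$$

The lower bound is given by the join of $K_{t-2}$ with an independent set, which has at most $t-2$ vertices of degree at least $t-1$. The same graph shows that the constant $2$ in the next theorem is optimal.

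**Theorem 2.** For every $\gamma>0$ and all sufficiently large $t$, every graph of average degree at least $(2+\gamma)t$ contains a strong $K_t$-immersion.

Lescure and Meyniel [16], and Abu-Khzam and Langston [1], conjectured that graphs with no $K_t$-immersion are $(t-1)$-colourable. The conjecture in [16] concerns strong immersions. It was recently proved for independence number two [6, 7], and the version in [1] holds asymptotically for graphs excluding a fixed complete bipartite subgraph [17]. The best general result was that chromatic number $3.54t+4$ forces a $K_t$-immersion [11]. We do not prove the conjecture, but we come within a factor of two.

**Corollary 3.** For $t\ge t_0$, every graph with no $K_t$-immersion is $(2t-5)$-degenerate, and hence $(2t-4)$-colourable. Every graph with no strong $K_t$-immersion is $(2+o(1))t$-colourable.

**Method.** Our starting point is the routing argument of Bustamante [3]. He finds the missing branch paths as a single-commodity flow through a reservoir, and he derives the cut condition from minimality. A small cut would split the graph into two pieces that obey the extremal bound by induction, and adding the two bounds gives a contradiction. In [3] this bounds the number of vertices in terms of the independence number.

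We apply the same scheme to the number of edges, where the resulting count is akin to Mader's [20]. If a minimal counterexample has a vertex of degree close to $t$, one flow into a reservoir gives the immersion exactly (Section 4). Otherwise we superpose one flow for each pair of branch vertices. The cut bound leaves some capacity to spare, and we use it to pass to edge-disjoint paths (Sections 5–7).

## 2. Tools

For a vertex set $S$, let $e(S)$ be the number of edges inside $S$, let $\partial(S)$ be the number of edges leaving $S$, and let $\operatorname{vol}(S)=\sum_{v\in S}d(v)$. Let $\mu_x$ be the uniform distribution on $N(x)$.

A *flow* is an antisymmetric function $\varphi$ on ordered pairs of adjacent vertices. Put $\operatorname{div}\varphi(v)=\sum_w\varphi(v,w)$, and write $|\varphi(e)|$ for the absolute value of $\varphi$ on an edge $e$. The flow is *from $a$ to $b$* if $\operatorname{div}\varphi=a-b$.

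We use the integral flow theorem, the Tutte–Berge formula, McDiarmid's bounded differences inequality, and the following results.

**Max-flow min-cut.** Let $a,b$ be probability distributions on the vertices with $a(S)-b(S)\le c\,\partial(S)$ for all $S$. Then there is a flow from $a$ to $b$ with $|\varphi(e)|\le c$ for all $e$.

**Lovász–Cherkassky theorem [4, 18].** Let $Q$ be a set of terminals in a multigraph whose degrees are all even. For $x\in Q$, let $\lambda(x)$ be the minimum size of an edge cut separating $x$ from $Q\setminus\{x\}$. There are edge-disjoint paths, each joining two distinct terminals and having no interior terminal, such that every $x\in Q$ is an end of exactly $\lambda(x)$ of them.

**Kahn's theorem [14, Theorem 1.2].** For all $r$ and $\xi>0$ there is $\alpha>0$ with the following property. Suppose a hypergraph with edges of size at most $r$ has nonnegative edge weights, every vertex has weighted degree at most $1$, and every two vertices have weighted codegree less than $\alpha$. Then it has a matching of size at least $1-\xi$ times the total weight.

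**Cheeger's inequality (see [5]).** If $g\ge0$ and every subset $S$ of the support of $g$ satisfies $\partial(S)\ge h\operatorname{vol}(S)$, then
$$\sum_{vw\in E}(g(v)-g(w))^2\ge \frac{h^2}2\sum_v d(v)g(v)^2 .$$
If $\partial(S)\ge h\min\{\operatorname{vol}(S),\operatorname{vol}(V\setminus S)\}$ for all $S$, then the lazy random walk has spectral gap at least $h^2/4$.

The next lemma is standard; compare [10].

**Lemma 4.** Let $0<\beta\le1$ and let $k$ be sufficiently large. Every graph with at least $(1+\beta)k$ vertices and at most $\beta^2k^2/100$ nonadjacent pairs contains a strong $K_{k+2}$-immersion.

*Proof.* Fewer than $\beta k/2$ vertices have more than $\beta k/4$ non-neighbours. Choose a set $T$ of $k+2$ other vertices. Join the nonadjacent pairs $x,y\in T$ in turn by edge-disjoint paths $xvy$ with $v\notin T$.

At any time, the number of $v\notin T$ for which $xv$ is absent or already used is at most the number of non-neighbours of $x$. The same holds for $y$. So at most $\beta k/2$ of the at least $\beta k-2$ choices of $v$ are excluded. ∎

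## 3. Critical graphs

Throughout, $k$ is a large integer and we seek $K_{k+2}$. Put $q(s)=ks-\binom{k+1}2$, and note that
$$\binom s2=q(s)+\frac{(k-s)(k-s+1)}2. \tag{1}$$

Call an $n$-vertex graph *heavy* if $n\ge k$ and it has more than $q(n)$ edges. By (1), this forces $n\ge k+2$. A heavy graph is *critical* if it contains no strong immersion of a heavy graph with smaller $|V|+|E|$. Every heavy graph contains a strong immersion of a critical graph.

**Lemma 5.** Let $G=(V,E)$ be critical, with $n$ vertices.

(a) We have $|E|=q(n)+1$. Every $S\subsetneq V$ satisfies $e(S)\le q(|S|)+\binom{u+1}2$, where $u=\max\{0,k-|S|\}$.

(b) For every vertex $v$, the complement of $G[N(v)]$ has matching number at most $d(v)-k-1$. In particular, $\delta(G)\ge k+1$.

(c) Every $S\subseteq V$ satisfies $\partial(S)\ge\frac k2\min\{|S|,\,n-|S|,\,k\}$.

*Proof.* Part (a) follows from minimality and (1).

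For (b), take a matching of size $\nu$ in the complement of $G[N(v)]$. Delete $v$ and add the matching, as in [8, 9]. The resulting graph is simple and is strongly immersed in $G$, so it is not heavy. Thus $q(n)+1-d(v)+\nu\le q(n-1)$, which gives (b).

For (c), we may assume that $1\le s=|S|\le n/2$. If $s\ge k$, then
$$\partial(S)\ge q(n)-q(s)-q(n-s)=\binom{k+1}2.$$
If $s<k$, put $u=\max\{0,k-n+s\}$. Either $u=0$, or $u\le k-s$ and $u+1\le s-1$. In both cases $u(u+1)\le(k-s)(s-1)$. Applying (a) to $V\setminus S$ gives
$$\partial(S)\ge ks-\binom s2-\binom{u+1}2\ge ks-\frac{k(s-1)}2\ge\frac{ks}2. \qquad ∎$$

## 4. Small minimum degree

**Proposition 6.** Let $G$ be critical, with $\delta(G)=k+1+m$. Then $G$ has a clique of order at least $k+2-m$. If $m\le k/20$, then $G$ contains a $K_{k+2}$-immersion.

*Proof.* Let $B$ be the closed neighbourhood of a vertex of minimum degree, so $|B|=k+2+m$. By Lemma 5(b), the complement $H$ of $G[B]$ has matching number at most $m$. Deleting the vertices of a maximum matching of $H$ from $B$ leaves the required clique.

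Now let $m\le k/20$. By the Tutte–Berge formula, there is $S\subseteq B$ with
$$|S|+\sum_{i=1}^p\lfloor |C_i|/2\rfloor\le m, \tag{2}$$
where $C_1,\dots,C_p$ are the components of $H-S$ with at least two vertices. Let $A$ be the set of isolated vertices of $H-S$, and put $B'=B\setminus S$. Vertices in different components of $H-S$ are adjacent in $G$. By (2),
$$\sum_i|C_i|\le3m,\qquad |A|\ge k+2-2m,\qquad |B'|\ge k+2.$$

If $p=0$, then $B'$ is a clique and we are done. Otherwise $m\ge1$. Let $C_1$ be a largest component, and put $c=\lfloor|C_1|/2\rfloor$ and $D=|C_1|-1$. Then $D\le2c\le2m$.

We will choose sets $Y_i\subseteq C_i$ of size $\lceil|C_i|/2\rceil$. The branch set will be $A\cup Y_1\cup\dots\cup Y_p$, which has at least $k+2$ vertices by (2). Pairs in different components use their direct edge, so only pairs inside a set $Y_i$ need routing.

*Step 1: a cut condition.* Let $E_0$ consist of the edges of $G[B']$ that do not have both ends in $C_1$. Each $y\in C_1$ has degree at least $(|B|-1)-(|B|-|C_1|)=D$ in $G-E_0$.

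Form a multigraph $G^*$ from $G-E_0$ by adding the following terminals:

- for each $y\in C_1$, a terminal $y^*$ joined to $y$ by $D$ parallel edges;
- one terminal $z$ joined to each vertex of $A$ by a single edge.

We claim that every cut separating a terminal $y^*$ from the other terminals has at least $D$ edges.

Suppose instead that fewer than $D$ edges leave $W\cup\{y^*\}$, where $W\subseteq V$. Then $W\cap C_1=\{y\}$ and $|W\cap A|<D$, so $|W\cap B'|\le5m$. The set $W'=W\setminus B'$ is nonempty, since otherwise all edges of $G-E_0$ at $y$ would lie in the cut.

No edge of $E_0$ meets $W'$, so fewer than $2m$ edges of $G$ join $W'$ to $V\setminus W$. Considering the degree of one vertex of $W'$ gives $|W|\ge k-m$. Both $W$ and $V\setminus W'$ are proper subsets of $V$, and the latter contains $B'$. By Lemma 5(a),
$$
\begin{aligned}
|E|&\le e(W)+e(V\setminus W')+2m\\
&\le q(|W|)+\binom{m+1}2+q(n-|W'|)+2m\\
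&\le q(n)+5mk-\binom{k+1}2+3m^2<q(n).
\end{aligned}
$$
This contradiction proves the claim.

*Step 2: choosing the reservoir.* Double every edge of $G^*$ and apply the Lovász–Cherkassky theorem. Each $y^*$ is an end of exactly $2D$ of the resulting paths.

Partition the terminals $y^*$ into two classes so as to maximise the number of paths between the classes. For each $y^*$, at least $D$ of its paths then end in the other class or at $z$. Choose $Y_1\subseteq C_1$ of size $\lceil |C_1|/2\rceil$ with all its terminals in the larger class. Put $R=C_1\setminus Y_1$, so $|R|=c$.

Giving these paths weight $1/2$ yields a flow in $G^*$ that respects unit capacities. In it, each $y^*$ with $y\in Y_1$ sends at least $D/2\ge|Y_1|-1$ units to $\{r^*:r\in R\}\cup\{z\}$. Apply the integral flow theorem and remove the added edges. We obtain edge-disjoint paths in $G-E_0$ from $Y_1$ to $R\cup A$ such that

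- exactly $|Y_1|-1$ start at each vertex of $Y_1$;
- at most $D$ end at each vertex of $R$;
- at most one ends at each vertex of $A$.

There are at most $c(c+1)$ of these paths. Extend those ending in $A$ by one edge to $R$, using each vertex of $R$ at most $c+1$ times.

For $i\ge2$, choose $Y_i$ arbitrarily. For each $y\in Y_i$, take $|Y_i|-1\le c$ distinct edges from $y$ to $R$.

We now have edge-disjoint trails ending in $R$, with $|Y_i|-1$ of them starting at each vertex of each $Y_i$. The number ending at any one vertex of $R$ is at most
$$D+(c+1)+\sum_{i\ge2}|Y_i|\le4c+2(m-c)\le4m.$$

*Step 3: pairing the trails.* Assign the trails starting at $y\in Y_i$ bijectively to the other vertices of $Y_i$. Consider the pairs $y,y'\in Y_i$ in turn, and let their assigned trails end at $r$ and $r'$. If $r=r'$, concatenate the trails. Otherwise, join them by two unused edges $ra,ar'$ with $a\in A$.

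Such a vertex $a$ exists: at most $c+1+4m\le6m$ edges between a given vertex of $R$ and $A$ are ever used, while $|A|>12m$.

The resulting trails are edge-disjoint, and each contains a path with the same ends. The only edges of $E_0$ that they use meet $R$. They therefore avoid the direct edges between branch vertices in different components. This gives the immersion. ∎

## 5. From flows to paths

The next lemma rounds a fractional routing by hypergraph matching, in the spirit of Haxell and Rödl [13].

**Lemma 7.** Fix $M\ge2$ and let $k$ be sufficiently large. Let $\Gamma$ be a graph with at most $Mk$ vertices, let $U\subseteq V(\Gamma)$, and let $0<\theta\le1-1/M$ satisfy $\theta|U|\ge(1+1/M)k$. Let $\mathcal P$ be the set of nonadjacent pairs in $U$.

Suppose that for each $xy\in\mathcal P$ there are probability distributions $a_{xy}$ on $N(x)$ and $a_{yx}$ on $N(y)$, and a flow $\varphi_{xy}=-\varphi_{yx}$ from $a_{xy}$ to $a_{yx}$. Suppose also that the following hold for all vertices $v$ and edges $e$:

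(R1) $a_{xy}(v)\le M/k$ and $|\varphi_{xy}(e)|\le M/k^2$ whenever $xy\in\mathcal P$;

(R2) $\theta\sum_{y:\,xy\in\mathcal P}a_{xy}(v)\le1-\theta$ for every $x\in U$;

(R3) $\theta^2\sum_{xy\in\mathcal P}|\varphi_{xy}(e)|\le(1-\theta)^2$, where the sum is over unordered pairs.

Then $\Gamma$ contains a strong $K_{k+2}$-immersion.

*Proof.* Implicit constants depend only on $M$.

*Step 1: sampling.* Select each vertex independently with probability $\theta$. Let $T$ be the set of selected vertices of $U$, and let $X$ be the set of all unselected vertices. Let $\mathcal P_T$ consist of the pairs of $\mathcal P$ inside $T$. Let $a'_{xy}$ be the restriction of $a_{xy}/(1-\theta)$ to $X$, and let $\varphi'_{xy}$ be the restriction of $\varphi_{xy}/(1-\theta)^2$ to $\Gamma[X]$.

Suppose a function of the selection changes by $O(k^{-j})$ when the status of one vertex changes. By McDiarmid's inequality, it is within $k^{2/3-j}$ of its mean with probability $1-\exp(-\Omega(k^{1/3}))$. Apply this

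- with $j=0$ to $|T|$;
- with $j=1$ to $a_{xy}(X)$, to $\sum_{y\in T:\,xy\in\mathcal P}a_{xy}(v)$ and to $\sum_{xy\in\mathcal P_T}|\varphi_{xy}(e)|$;
- with $j=2$ to $\sum_{w\in X}\varphi_{xy}(v,w)$.

There are polynomially many such functions. We may therefore fix an outcome in which $|T|\ge(1+1/(2M))k$ and, uniformly,
$$a'_{xy}(X)=1+o(1),\qquad \operatorname{div}\varphi'_{xy}(v)=a'_{xy}(v)-a'_{yx}(v)+O(k^{-4/3})\quad(v\in X), \tag{3}$$
$$\sum_{y:\,xy\in\mathcal P_T}a'_{xy}(v)\le1+o(1),\qquad \sum_{xy\in\mathcal P_T}|\varphi'_{xy}(e)|\le1+o(1). \tag{4}$$
Cancelling directed cycles preserves (3) and (4), so we may assume that every $\varphi'_{xy}$ is acyclic.

*Step 2: weighted paths.* Fix $xy\in\mathcal P_T$, listed in either order, and let $\varphi^+$ be the positive part of $\varphi'_{xy}$. For $v\in X$ put
$$\kappa(v)=\sum_w\varphi^+(v,w)+a'_{yx}(v)+k^{-5/4}.$$
By (3), $\kappa(v)\ge a'_{xy}(v)+\sum_u\varphi^+(u,v)$.

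Start mass $a'_{xy}(v)$ at each $v\in X$ and move it by the following Markov rule. Of the mass at $v$, a fraction $\varphi^+(v,w)/\kappa(v)$ moves to $w$, a fraction $a'_{yx}(v)/\kappa(v)$ is *delivered* at $v$, and the remainder is lost.

By induction along a topological order, the total mass visiting $v$ is at most $\kappa(v)$. Hence the mass crossing an edge $e$ is at most $|\varphi'_{xy}(e)|$, and the mass delivered at $v$ is at most $a'_{yx}(v)$. The total loss is at most $Mk\cdot k^{-5/4}=o(1)$. Since $\kappa(v)\ge k^{-5/4}$, every transition along an edge has probability $O(k^{-3/4})$.

For a path $P$ in $\Gamma[X]$, possibly a single vertex, give the path $xPy$ weight equal to the mass that follows $P$ and is then delivered. As $\sum_e|\varphi'_{xy}(e)|=O(1)$, the paths for which $P$ has more than $L$ edges have total weight $O(1/L)$. Discard them, where $L$ is a large constant. The remaining weight for $xy$ lies between $1-O(1/L)-o(1)$ and $1+o(1)$.

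*Step 3: matching.* Define a hypergraph on $\mathcal P_T\cup E(\Gamma)$. Each remaining path $xPy$ gives a hyperedge of the same weight, consisting of the pair $xy$ and the edges of the path. Hyperedges have size at most $L+3$. By Step 2 and (4), all weighted degrees are at most $1+o(1)$.

The codegrees are bounded as follows.

- Two members of $\mathcal P_T$ have codegree $0$. A member of $\mathcal P_T$ and an edge have codegree $O(1/k)$, by (R1).
- Two $T$–$X$ edges occur together for at most one pair, so they have codegree $O(1/k)$.
- An edge $xv$ with $x\in T$ and an edge $e$ inside $X$ have codegree at most $\sum_y|\varphi'_{xy}(e)|=O(1/k)$.
- Let $e,e'$ lie inside $X$. Of the mass crossing either one, a fraction $O(Lk^{-3/4})$ crosses the other within the next $L$ steps. By (4), their codegree is $O(Lk^{-3/4})$.

Rescale the weights by $1-o(1)$ and apply Kahn's theorem. For any fixed $\xi>0$, taking $L$ and then $k$ large gives edge-disjoint paths, with interiors in $X$, for all but $\xi k^2$ pairs of $\mathcal P_T$. Together with the edges of $\Gamma[T]$, they form a strong immersion of a graph on $T$ with at most $\xi k^2$ nonadjacent pairs. Lemma 4, with $\beta=1/(2M)$ and $\xi=\beta^2/100$, finishes the proof. ∎

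## 6. Large minimum degree and few vertices

In this section and the next, fix $0<\eta\le1/20$.

**Lemma 8.** Fix $C\ge1$ and let $k$ be sufficiently large. Every critical graph $G$ with $n\le Ck$ and $\delta(G)\ge(1+\eta)k$ contains a strong $K_{k+2}$-immersion.

*Proof.* We apply Lemma 7 with $\Gamma=G$, $U=V$ and $a_{xy}=\mu_x$. For nonadjacent $x,y$, put
$$c_{xy}=|N(x)\cap N(y)|,\qquad \rho_{xy}=1-\frac{\eta\, c_{xy}}{2n}.$$
Then $\rho_{xy}\ge1/(1+\eta)$ and $\rho_{xy}\ge1-c_{xy}/n$. For every $S$, Lemma 5(c) gives
$$\mu_x(S)-\mu_y(S)\le\min\Big\{\frac{|S|}{(1+\eta)k},\ \frac{n-|S|}{(1+\eta)k},\ 1-\frac{c_{xy}}n\Big\}\le\frac{2\rho_{xy}}{k^2}\,\partial(S).$$
So there is a flow $\varphi_{xy}$ from $\mu_x$ to $\mu_y$ with $|\varphi_{xy}(e)|\le2\rho_{xy}/k^2$. This gives (R1).

Let $h(x)$ be the number of non-neighbours of $x$. By Lemma 5(c) again,
$$\sum_{y:\,xy\in\mathcal P}c_{xy}=\partial(N(x)\cup\{x\})\ge\frac k2\min\{h(x),k\}\ge\frac{k\,h(x)}{2C}.$$
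Hence $\sum_{xy\in\mathcal P}\rho_{xy}\le(1-\sigma)|\mathcal P|$, where $\sigma=\eta/(4C^2)$. By (1), $|\mathcal P|\le(n-k)^2/2$. Therefore
$$\sum_{xy\in\mathcal P}|\varphi_{xy}(e)|\le(1-\sigma)\frac{(n-k)^2}{k^2}.$$

Choose a constant $0<\beta\le\eta/2$ with $(1+\beta)\sqrt{1-\sigma}\le1-\beta/\eta$, and put $\theta=(1+\beta)k/n$. Since $n-k\ge\eta k$,
$$\theta\sqrt{1-\sigma}\;\frac{n-k}k\le\Big(1-\frac\beta\eta\Big)\frac{n-k}n\le1-\theta .$$
This gives (R3). Since $\theta n\le d(x)$, we have $\theta h(x)/d(x)\le1-\theta$, which gives (R2).

Finally, $\theta\le(1+\eta/2)/(1+\eta)$ and $\theta|U|=(1+\beta)k$. So Lemma 7 applies with $M$ depending only on $\eta$ and $C$. ∎

## 7. Large minimum degree and many vertices

Put $\varepsilon=\eta/1000$ and $\psi(s)=\varepsilon k^2(s/k)^{9/10}$. We first pass to a sublinear expander, in the spirit of Komlós and Szemerédi [15]. We need one that retains most of the cut bound, and in which many vertices keep degree well above $k$.

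**Lemma 9.** Let $G$ be critical, with $n\ge\varepsilon^{-2}k$ and $\delta(G)\ge(1+\eta)k$. Then $G$ has an induced subgraph $\Gamma=G[W]$, with $|W|=Nk$ for some real $N\ge50/\eta$, such that:

(X1) $\delta(\Gamma)\ge0.9k$, and $e(S)\le k|S|$ for all $S\subseteq W$;

(X2) the set $U=\{x\in W:d_\Gamma(x)\ge(1+\eta/2)k\}$ has size at least $|W|/2$;

(X3) $\partial_\Gamma(S)\ge0.4k\min\{|S|,|W\setminus S|,k\}$ for all $S\subseteq W$;

(X4) $\partial_\Gamma(S)\ge\psi(|S|)/11$ whenever $k\le|S|\le|W|/2$.

*Proof.* Put
$$F(S)=e(S)-k|S|-\partial_G(S)/100.$$
Call $S$ *admissible* if $|S|\ge k$ and $F(S)\ge-\psi(|S|)-0.45k^2$. The set $V$ is admissible, since $F(V)\ge-k^2$ and $\psi(n)\ge k^2$. Let $W$ be a minimal admissible set.

By Lemma 5(a), $e(W)\le k|W|-k^2/2$. Hence
$$0.05k^2+\partial_G(W)/100\le\psi(|W|)\le\varepsilon k|W|.$$
This gives $N\ge50/\eta$ and $\partial_G(W)\le\eta k|W|/10$. So at most $|W|/5$ vertices of $W$ have more than $\eta k/2$ neighbours outside $W$, which proves (X2). The second part of (X1) follows from Lemma 5(a).

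Let $S\subseteq W$ with $1\le s=|S|\le|W|/2$. We have
$$F(W)=F(S)+F(W\setminus S)+1.02\,\partial_\Gamma(S).$$
The set $W\setminus S$ has at least $k$ vertices and is not admissible. By concavity of $\psi$,
$$1.02\,\partial_\Gamma(S)\ge-F(S)-s\,\psi'(|W|-s).$$

If $s<k$, the right side is at least $ks-\binom s2-\varepsilon ks$. This gives (X3) for such sets, and $s=1$ gives the minimum degree bound.

If $s\ge k$, then $S$ is not admissible, and $s\psi'(|W|-s)\le s\psi'(s)=0.9\psi(s)$. The right side is then at least $0.45k^2+0.1\psi(s)$. This gives (X3) and (X4). ∎

For the rest of this section, $\Gamma,W,U,N$ are as in Lemma 9. Degrees, cuts and the distributions $\mu_x$ refer to $\Gamma$.

### 7.1. Bounded $N$

Here the spare capacity comes from routing three pairs at a time.

**Lemma 10.** Fix $N_0$ and let $k$ be sufficiently large. If $N\le N_0$, then $\Gamma$ contains a strong $K_{k+2}$-immersion.

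*Proof.* Put $K=0.4k^2$. For $x,y\in U$ and $S\subseteq W$, (X3) gives
$$K(\mu_x(S)-\mu_y(S))\le\partial(S).$$

Take distinct $x,y,z\in U$. Give every edge of $\Gamma$ capacity $1$. Add a terminal $x^*$, joined to each $v\in N(x)$ with capacity $K\mu_x(v)$, and add $y^*,z^*$ in the same way. The cut around $S\cup\{x^*\}$ has capacity at least
$$K(1-\mu_x(S))+K\mu_y(S)+\partial(S)\ge K,$$
and likewise for $y^*$ and $z^*$.

Scale the capacities to even integers, apply the Lovász–Cherkassky theorem, and scale back. We obtain weighted paths that respect the capacities and have total weight $K$ at each terminal. So every added edge is saturated, and each pair of terminals is joined by weight exactly $K/2$.

Multiply by $2/K$ and remove the terminals. For the pair $xy$ this gives a flow $\varphi^z_{xy}$ from a probability distribution $a^z_{xy}$ on $N(x)$ to a probability distribution $a^z_{yx}$ on $N(y)$. The same holds for the other two pairs, and
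$$a^z_{xy}+a^y_{xz}=2\mu_x,\qquad |\varphi^z_{xy}(e)|+|\varphi^y_{xz}(e)|+|\varphi^x_{yz}(e)|\le2/K.$$

Do this once for each triple in $U$. Let $a_{xy}$ and $\varphi_{xy}$ be the averages over $z\in U\setminus\{x,y\}$. Then $a_{xy}(v)\le2/k$ and $|\varphi_{xy}(e)|\le5/k^2$, which gives (R1). Summing over all pairs, adjacent or not,
$$\sum_y a_{xy}=(|U|-1)\mu_x,\qquad \sum_{xy}|\varphi_{xy}(e)|\le\frac1{|U|-2}\binom{|U|}3\frac2K\le\frac{|U|^2}{1.2k^2}.$$

Put $\theta=(1+\eta/8)k/|U|$. By (X2) and $N\ge50/\eta$, we have $\theta\le\eta/20$. Conditions (R2) and (R3) now follow from
$$\frac{1+\eta/8}{1+\eta/2}\le1-\frac\eta4\le1-\theta,\qquad \frac{(1+\eta/8)^2}{1.2}<0.9<(1-\theta)^2.$$
So Lemma 7 applies with $M$ depending only on $\eta$ and $N_0$. ∎

### 7.2. Large $N$

Here we route along random walks, an idea of Broder, Frieze and Upfal [2]. All implicit constants depend only on $\eta$. No relation between $N$ and $k$ is assumed.

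Put $\ell=\lceil N^{1/4}\rceil$. An *excursion* from $x$ consists of two steps of simple random walk followed by $\ell$ steps of lazy random walk. The lazy walk stays put with probability $1/2$. Let $\pi(v)=d(v)/\operatorname{vol}(W)$.

**Lemma 11.** Consider an excursion from any vertex $x$.

(a) Conditional on any first step, the law of its endpoint is within $O(N^{-1/2})$ of $\pi$ in total variation.

(b) Let $g_x(e)$ be the expected number of traversals of $e$ after the first step. Then $\big(\sum_e g_x(e)^2\big)^{1/2}=O(1/k)$.

*Proof.* By (X1), $\operatorname{vol}(S)\le2k|S|+\partial(S)$. Together with (X3) and (X4), this shows that for $r\ge1$,
$$\partial(S)=\Omega(r^{-1/10})\operatorname{vol}(S)\quad\text{whenever }|S|\le\min\{rk,|W|/2\}. \tag{5}$$
In particular, the lazy walk has spectral gap $\Omega(N^{-1/5})$.

Write $\|f\|^2=\sum_v d(v)f(v)^2$. Start the lazy walk from $\mu_u$, for any vertex $u$. Let $p_j$ be its law after $j$ steps, and put $f_j(v)=p_j(v)/d(v)$. By (X1), $\|f_0\|^2\le2/k^2$ and $\operatorname{vol}(W)\le2Nk^2$. The total variation distance from $p_\ell$ to $\pi$ is therefore at most
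$$\tfrac12\sqrt{\operatorname{vol}(W)}\,\|f_0\|\exp(-\Omega(\ell N^{-1/5}))\le\sqrt N\exp(-\Omega(N^{1/20})).$$
This proves (a).

For (b) we use a Nash-type argument; compare [12]. The lazy transition operator $P$ is self-adjoint for this norm, has spectrum in $[0,1]$, and satisfies $f_{j+1}=Pf_j$. Hence
$$\|f_j\|^2-\|f_{j+1}\|^2\ge\langle f_j,(I-P)f_j\rangle=\tfrac12\sum_{vw\in E(\Gamma)}(f_j(v)-f_j(w))^2. \tag{6}$$
So $z_j=k^2\|f_j\|^2$ is nonincreasing and at most $2$.

Suppose that $z_j\ge10/N$, and let $g=\max\{f_j-\|f_j\|^2/4,\,0\}$. We have $\sum_v d(v)f_j(v)=1$ and, pointwise, $g^2\ge f_j^2-\|f_j\|^2f_j/2$. Thus $\|g\|^2\ge\|f_j\|^2/2$. The support of $g$ has volume at most $4/\|f_j\|^2$, so it has at most $5k/z_j\le|W|/2$ vertices.

Apply Cheeger's inequality to $g$, using (5) with $r=5/z_j$. The differences of $g$ along edges are at most those of $f_j$ in absolute value, so (6) gives
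$$z_{j+1}\le z_j(1-cz_j^{1/5})$$
for a constant $c>0$. It follows that $z_{j+1}^{-1/5}\ge z_j^{-1/5}+c/5$. Consequently $z_j=O((j+1)^{-5}+1/N)$ for every $j$, and
$$\sum_{j=0}^{\ell}\|f_j\|=O\Big(\frac{1+\ell/\sqrt N}{k}\Big)=O(1/k). \tag{7}$$

A simple or lazy step from the law $v\mapsto d(v)f(v)$ crosses $vw$ with probability at most $f(v)+f(w)$. The vector of these probabilities has Euclidean norm at most $\sqrt2\|f\|$. The second step of the excursion starts from $\mu_x$, and its lazy part starts from a mixture of the distributions $\mu_u$. So (b) follows from (7) and the triangle inequality. ∎

**Lemma 12.** There is $N_0=N_0(\eta)$ such that, if $N\ge N_0$ and $k$ is sufficiently large in terms of $\eta$, then $\Gamma$ contains a strong $K_{k+2}$-immersion.

*Proof.* Put $\tau=\lfloor(1+\eta/2)k\rfloor$. Independently for each $i\in[\tau]$, choose $x_i\in U$ uniformly, and then choose a uniformly random injection $j\mapsto u_{ij}$ from $[\tau]\setminus\{i\}$ to $N(x_i)$.

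Condition on these choices. Independently for each unordered pair $\{i,j\}$, take excursions $Z_{ij}$ and $Z_{ji}$ with first steps $x_iu_{ij}$ and $x_ju_{ji}$. Couple them so that their endpoints agree with probability $1-O(N^{-1/2})$, as Lemma 11(a) allows.

Call $\{i,j\}$ *good* if all of the following hold:

- the two endpoints agree;
- $Z_{ij}$ avoids every $x_h$ with $h\ne i$, and $Z_{ji}$ avoids every $x_h$ with $h\ne j$;
- neither walk shares an edge with a walk belonging to another pair.

We bound the probability that $Z_{ij}$ violates the second or third condition.

*Meeting another $x_h$.* For $h\ne i$, the walk $Z_{ij}$ is independent of $x_h$. It meets some such $x_h$ with probability at most $\tau(\ell+3)/|U|=O(\ell/N)$.

*Sharing an edge with $Z_{hl}$, where $h\ne i$ and $\{h,l\}\ne\{i,j\}$.* These two walks are independent, and $Z_{hl}$ is an excursion from a uniform vertex of $U$. Its initial law $p$ satisfies $p(v)/d(v)\le2/(Nk^2)$ for all $v$. Both simple and lazy steps preserve this bound. So each step crosses any given edge with probability at most $4/(Nk^2)$. Summing over $h,l$ and over the steps of both walks gives
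$$\tau^2(\ell+2)^2\cdot\frac4{Nk^2}=O(N^{-1/2}).$$

*Sharing an edge with $Z_{il}$, where $l\ne j$.* Given $x_i=x$, these walks are distributed as two independent excursions from $x$ conditioned on having different first steps. That event has probability at least $1/2$. Let $b$ be the uniform distribution on the edges at $x$; its Euclidean norm is at most $k^{-1/2}$. By Lemma 11(b) and Cauchy–Schwarz, the walks share an edge with probability at most
$$2\sum_e\big(2b(e)g_x(e)+g_x(e)^2\big)=O(k^{-3/2}).$$
Summing over $l$ gives $O(k^{-1/2})$.

Thus each pair fails to be good with probability $O(N^{-1/2}+k^{-1/2})$. For $N_0$ and $k$ large, some outcome has at most $\eta^2k^2/1600$ pairs that are not good. Fix such an outcome, and delete the indices that lie in no good pair. There are at most $\eta^2k/800$ of these, so at least $(1+\eta/4)k$ indices remain. Their vertices $x_i$ are distinct, by the second condition.

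For each good pair, $Z_{ij}\cup Z_{ji}$ contains an $x_i$–$x_j$ path avoiding all other $x_h$. These paths are edge-disjoint. So the graph of good pairs on the remaining indices is strongly immersed in $\Gamma$. Apply Lemma 4 with $\beta=\eta/4$. ∎

## 8. Proofs of the main results

**Proposition 13.** For every $0<\eta\le1/20$ and all sufficiently large $k$, every critical graph with minimum degree at least $(1+\eta)k$ contains a strong $K_{k+2}$-immersion.

*Proof.* If $n\le\varepsilon^{-2}k$, apply Lemma 8. Otherwise, take $\Gamma$ from Lemma 9 and $N_0$ from Lemma 12. Apply Lemma 12 if $N\ge N_0$, and Lemma 10 if $N<N_0$. In each case the lower bound required on $k$ depends only on $\eta$. ∎

*Proof of Theorem 1.* The lower bound was given in the introduction. For the upper bound, put $k=t-2$. A graph with $n\ge k$ vertices and more than $q(n)$ edges contains an immersion of a critical graph $G$. If $\delta(G)\le1.05k$, Proposition 6 gives a $K_t$-immersion in $G$. Otherwise, Proposition 13 with $\eta=1/20$ gives one. ∎

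*Proof of Theorem 2.* Put $k=\lfloor(1+\gamma/2)t\rfloor$. Fix $0<\eta\le1/20$ with $(1-\eta)(1+\gamma/2)>1$. A graph of average degree at least $(2+\gamma)t\ge2k$ is heavy, so it contains a strong immersion of a critical graph $G$. If $\delta(G)\ge(1+\eta)k$, apply Proposition 13. Otherwise, Proposition 6 gives a clique in $G$ of order at least $(1-\eta)k$, which is at least $t$ for large $t$. ∎

*Proof of Corollary 3.* By Theorem 1, every nonempty subgraph of a graph with no $K_t$-immersion has average degree less than $2t-4$. (For subgraphs with fewer than $t-2$ vertices this is trivial.) The first assertion follows. The second follows from Theorem 2 in the same way. ∎

**Remaining questions.** Our proof needs $t$ to be large, and we do not know whether Theorem 1 holds for every $t$. Nor do we know whether the exact formula holds for strong immersions; only Proposition 6 routes paths through branch vertices. The question of Dvořák and Yepremyan [9], whether minimum degree $t$ forces a $K_t$-immersion, also remains open.

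## References

1. F. N. Abu-Khzam and M. A. Langston, Graph coloring and the immersion order, *COCOON 2003*, LNCS 2697, 394–403.
2. A. Z. Broder, A. M. Frieze and E. Upfal, Existence and construction of edge-disjoint paths on expander graphs, *SIAM J. Comput.* 23 (1994).
3. S. Bustamante, Totally odd clique immersions in graphs with bounded independence number, arXiv:2611.28470.
4. B. V. Cherkassky, A solution of a problem on multicommodity flows in a network, *Ekonomika i Mat. Metody* 13 (1977).
5. F. R. K. Chung, *Spectral Graph Theory*, AMS, 1997.
6. J. C. Dahlke, The Abu-Khzam–Langston conjecture for graphs with $\alpha(G)=2$, arXiv:2605.28159.
7. Z. Deng and C. Wu, Strong complete immersions in graphs with independence number two, arXiv:2611.00956.
8. M. DeVos, Z. Dvořák, J. Fox, J. McDonald, B. Mohar and D. Scheide, A minimum degree condition forcing complete graph immersion, *Combinatorica* 34 (2014), 279–298.
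9. Z. Dvořák and L. Yepremyan, Complete graph immersions and minimum degree, arXiv:1512.00513.
10. J. Fox and F. Wei, On the number of cliques in graphs with a forbidden subdivision or immersion, arXiv:1606.06810.
11. G. Gauthier, T.-N. Le and P. Wollan, Forcing clique immersions through chromatic number, *European J. Combin.* 81 (2019); arXiv:1703.08235.
12. S. Goel, R. Montenegro and P. Tetali, Mixing time bounds via the spectral profile, *Electron. J. Probab.* 11 (2006).
13. P. E. Haxell and V. Rödl, Integer and fractional packings in dense graphs, *Combinatorica* 21 (2001).
14. J. Kahn, A linear programming perspective on the Frankl–Rödl–Pippenger theorem, *Random Structures Algorithms* 8 (1996).
15. J. Komlós and E. Szemerédi, Topological cliques in graphs II, *Combin. Probab. Comput.* 5 (1996).
16. F. Lescure and H. Meyniel, On a problem upon configurations contained in graphs with given chromatic number, *Ann. Discrete Math.* 41 (1989).
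17. H. Liu, G. Wang and D. Yang, Clique immersion in graphs without a fixed bipartite graph, arXiv:2011.10961.
18. L. Lovász, On some connectivity properties of Eulerian graphs, *Acta Math. Acad. Sci. Hungar.* 28 (1976).
19. W. Mader, Homomorphiesätze für Graphen, *Math. Ann.* 178 (1968).
20. W. Mader, Minimale $n$-fach kantenzusammenhängende Graphen, *Math. Ann.* 191 (1971).
21. A. Thomason, The extremal function for complete minors, *J. Combin. Theory Ser. B* 81 (2001).
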